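\documentclass[runningheads]{llncs}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ve}[1]{\mathbf{#1}}
\newcommand{\va}{\ve{a}}
\newcommand{\ha}{\hat{\ve{a}}}
\newcommand{\vv}{\ve{v}}
\newcommand{\vw}{\ve{w}}
\newcommand{\vx}{\ve{x}}
\newcommand{\vy}{\ve{y}}
\newcommand{\vz}{\ve{z}}
\newcommand{\vo}{\ve{0}}
\newcommand{\vth}{\boldsymbol{\theta}}
\newcommand{\vxi}{\boldsymbol{\xi}}
\newcommand{\PN}[1]{\textsc{#1}}

\title{Short Certificates for Subset Sum and Integer Programs with Few Rows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{Short Certificates for Subset Sum and IPs with Few Rows}
\institute{}

\begin{document}
\maketitle

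\begin{abstract}
We study how much nondeterminism is needed to solve integer programs with few rows.
The basic case is \PN{Subset Sum} with a $k$-bit target.
The obvious certificate spends one bit per item, and the number of items may be exponential in~$k$.
Drucker, Nederlof, and Santhanam, and later W{\l}odarczyk, asked whether a polynomial-time verifier can do with $k^{\Oh(1)}$ bits.

We show that it can.
Our first result is a certificate of $\Oh(k^4)$ bits, which names a few items and decides each of the others by a majority vote of interval tests on residues.
It extends to multiple-choice programs with $m$ rows, coefficients bounded by $\Delta$, and $N$ options, where its length is polynomial in $m$, $\log\Delta$, and $\log N$.
Our second result describes an \emph{optimal} solution by a polynomial number of bits in the same quantities, for arbitrarily large costs and also for separable convex objectives.
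In particular, \PN{Knapsack} has certificates polynomial in the bit length of the capacity alone.

The proofs combine gradual refinement and sparse updates with Fourier analysis and boosting.

\keywords{integer programming, subset sum, knapsack, limited nondeterminism, certificates, parameterized complexity, sensitivity}
\end{abstract}

\section{Introduction}

This paper concerns integer programs with few equality constraints, in the two forms
\begin{gather}
 \min\{f(\vx) \mid A\vx=\ve{b},\ \ve{l}\le\vx\le\ve{u},\ \vx\in\Z^n\}, \text{ and} \tag{IP}\label{IP}\\
 \min\Big\{\sum_{i=1}^n c_{x_i} \ \Big|\ \sum_{i=1}^n \va_{x_i}=\ve{b},\ x_i\in O_i \text{ for all } i\Big\}. \tag{MC}\label{MC}
\end{gather}
In~\eqref{IP}, the matrix $A\in\Z^{m\times n}$ has $m$ rows, the bounds are integral, and $f(\vx)=\sum_j f_j(x_j)$, where each $f_j\colon\Z\to\Z$ is convex and can be evaluated in polynomial time.
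In the \emph{multiple-choice program}~\eqref{MC}, the \emph{bricks} $O_1,\dots,O_n$ partition $\{1,\dots,N\}$ into consecutive intervals, and each \emph{option} $o$ has a vector $\va_o\in\Z^m$ and a cost $c_o\in\Z$.
In both cases $\Delta\ge1$ bounds the absolute values of the coefficients of the constraints.
Boldface letters are vectors, and $\vw\vx$ is a dot product.
\PN{Subset Sum} is~\eqref{MC} with one row, no costs, and bricks offering the two values $0$ and $a_i$.

Such programs are usually solved by dynamic programming.
For \PN{Subset Sum} with a target $t$ of $k$ bits, Bellman's table~\cite{Bellman} has $2^{\Oh(k)}$ columns, and it is filled by one sweep over the items.
Many other parameterized algorithms have a different shape: they guess $k^{\Oh(1)}$ bits and then run in polynomial time.
A problem with an algorithm of the second kind is said to have a \emph{polynomial certificate}.
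Some problems solved by tables, such as those parameterized by pathwidth, are believed to have none~\cite{DNS,Wlodarczyk}.

It has been unclear on which side \PN{Subset Sum} lies.
If items may be reused without limit, some solution uses only $\Oh(k)$ different items~\cite{ES}, and it can be written down.
If each item may be used once, there can be a unique solution that takes exponentially many items and omits exponentially many others.
Listing the solution when $n<t^{\varepsilon}$, and running Bellman's algorithm otherwise, gives certificates of length $2^{\varepsilon k}$ for every fixed $\varepsilon>0$.
We know of no earlier bound polynomial in~$k$.

\subsection{Our Contribution}

The following question goes back to Drucker, Nederlof, and Santhanam~\cite{DNS}, and it is the subject of a paper of W{\l}odarczyk~\cite{Wlodarczyk}.

\begin{quote}
\emph{Can \PN{Subset Sum} be verified in polynomial time from a certificate whose length is polynomial in the bit length of the target?}
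\end{quote}

We answer it positively.
Our certificates are compressed solutions: a deterministic \emph{decoder} expands the certificate, and the result is checked against the constraints.
The bounds use a quantity $d=\Oh(m\log(2m\Delta))$, which is defined in Section~\ref{sec:prel}.
For \PN{Subset Sum} we have $d=\Oh(k)$.

\begin{theorem}\label{thm:feas}
There is a decoder such that, for every feasible instance of~\eqref{MC}, some string of $\Oh(d^2(d+\log N)\log N)$ bits is decoded to the lexicographically smallest feasible solution.
The decoder makes one pass over the options and runs in time $N(d\log N)^{\Oh(1)}$.
\end{theorem}

For \PN{Subset Sum} the certificate has a simple form.
It gives the status of $\Oh(k^2\log n)$ items and lists $\Oh(k^2\log n)$ tests.
Apart from a constant test, each test applies to a suffix of the item list and asks whether $wa_i \bmod G$ lies in a given interval or in its mirror image.
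Every remaining item is taken or left according to the vote of the tests.

Costs with few bits can be treated as one more row.
Arbitrary costs need a different argument, which gives a larger polynomial.

\begin{theorem}\label{thm:opt}
There is a polynomial-time decoder such that, for every feasible instance of~\eqref{MC}, some string of $\Oh(d^6\log^2N)$ bits is decoded to an optimal solution.
The same holds for~\eqref{IP}, with $N=2+2n\|\ve{u}-\ve{l}\|_\infty$ in the bound on the length.
\end{theorem}

The length does not depend on $\ve{b}$ or on the objective.
The string describes an optimal solution, but does not prove its optimality.
Thus it certifies that the optimum is at most a given bound.
The dependence on $N$ can be removed in the standard cases.

\begin{corollary}\label{cor:main}
The following decision problems have polynomial certificates.
\begin{enumerate}[label=(\roman*)]
\item \PN{Subset Sum} with a $k$-bit target, of length $\Oh(k^4)$.
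\item \PN{Knapsack} with a $k$-bit capacity and arbitrary profits, of length $\Oh(k^8)$.
\item Program~\eqref{IP} with a linear objective and arbitrary bounds, of length $(m\log(2\Delta))^{\Oh(1)}$.
\item \PN{Subset Sum} in a finite abelian group $\Gamma$, given as a product of cyclic groups, of length $(\log|\Gamma|)^{\Oh(1)}$.
\end{enumerate}
\end{corollary}

Hence \PN{Subset Sum} reduces in polynomial time to the satisfiability of a circuit with $\Oh(k^4)$ inputs.
We do not claim faster algorithms: trying all certificates is slower than dynamic programming.

\paragraph{Techniques.}
Our proofs bear some resemblance to the algorithm of Hunkenschr\"oder, Kouteck\'y, Levin, and Vu~\cite{HKLV} for programs of small dual treedepth.
They refine an instance one variable at a time, show by an exchange argument that each refinement moves the optimum by a \emph{sparse update}, and find the update by convolving small tables of partial sums.
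A sparse update is just what a certificate can afford to spell out.
However, their chain of updates has $n$ links per scaling phase, and the size of a link is bounded by a Graver norm, which is exponential in $k$.

For Theorem~\ref{thm:opt} we build a chain in which both quantities are polynomial, by refining one \emph{linear form} at a time.
An exchange argument shows that the difference between the optimum and its relaxation has no part that sums to zero.
We deduce that all but a few terms of the difference nearly vanish under a single linear form modulo one (Theorem~\ref{thm:sens}).
The certificate names this form and the few exceptions, and the rounded form becomes a new row.
Fewer than $2d$ such steps are possible.

For Theorem~\ref{thm:feas} we convolve probability distributions of sparse updates instead of cost tables, adding one brick at a time.
Since no update improves the solution, some Fourier coefficient predicts the solution slightly better than chance.
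Boosting makes the prediction exact.

\subsection{Related Work}

Compression of witnesses was studied by Harnik and Naor~\cite{HN}, and its parameterized theory by Drucker et al.~\cite{DNS}.
The closest work to ours is that of W{\l}odarczyk~\cite{Wlodarczyk}.
He shows that several problems, including $0/1$ programming parameterized by the number of rows, have polynomial certificates if and only if \PN{Subset Sum} does.
Corollary~\ref{cor:main} therefore settles this whole class.
He also shows that \PN{Subset Sum} in permutation groups is at least as hard to certify as \PN{3-Coloring} parameterized by pathwidth, which suggests that commutativity is essential in part~(iv).

Eisenbrand and Weismantel~\cite{EW} prove that an optimal vertex of the linear relaxation is within $\ell_1$-distance $m(2m\Delta+1)^m$ of an integer optimum.
This distance is exponential in our parameter.
Lexicographically extreme solutions are known to have small support when there are no upper bounds; see Jansen, Ohnesorge, and Schumacher~\cite{JOS} for a recent use.
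Chen, Mao, and Zhang~\cite{CMZ1,CMZ2} recently obtained algorithms for bounded variables in which the exponent of $\Delta$ is linear in $m$.
Their structure theorem removes a few items and gives the others coordinates in a generalized arithmetic progression, which is similar in spirit to the lifting in Section~\ref{sec:lift}.
It is aimed at running time, and we do not use it.

Our remaining tools are classical.
Characteristic functions have long been used to study subset sums~\cite{Halasz,AF}.
Rounding a character to obtain a new coordinate, and counting dissociated sets, are standard in additive combinatorics~\cite{TV}.
The boosting argument is that of Freund and Schapire~\cite{FS}.
Jackson~\cite{Jackson} boosted Fourier characters to learn DNF formulas, and Moran and Yehudayoff~\cite{MY} used majority votes for sample compression.
What we add is that the absence of improving updates supplies the predictors, and that these predictors are cheap to evaluate.

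\section{Preliminaries}\label{sec:prel}

For integers $a,b$ we let $[a,b]$ be the set of integers from $a$ to $b$, and $[n]=[1,n]$.
Logarithms are binary, and $\ee(x)=\exp(2\pi\mathrm{i}x)$.
For a rational $x$ with odd denominator, $\lfloor x\rceil$ is the nearest integer and $\langle x\rangle=x-\lfloor x\rceil$.
Both maps are odd.
We assume that $N\ge2$ and that no brick is empty.

\paragraph{Certificates.}
A decision problem has \emph{certificates of length $\ell$} if some deterministic polynomial-time algorithm accepts each yes-instance together with some string of at most $\ell$ bits, and accepts no other instance with any string.
Our verifiers run a decoder, reject if the string is malformed, and otherwise test the decoded solution.
They cannot accept a no-instance, so we only need to exhibit a good string.

\paragraph{Short relations.}
Throughout, $d$ is the least positive integer with
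\begin{equation}\label{eq:d}
 2^{d/2}>3\,(9d\Delta)^m .
\end{equation}
Thus $m\le d$ and $d=\Oh(m\log(2m\Delta))$.
A \emph{relation} among a family of vectors is a vanishing linear combination with coefficients in $\{-1,0,1\}$, not all zero.

\begin{lemma}[Folklore]\label{lem:rel}
Every family of $d$ vectors from $[-2\Delta,2\Delta]^m$ has a relation.
\end{lemma}
\begin{proof}
The $2^d$ subset sums take at most $(4d\Delta+1)^m<2^d$ values.
Subtract two that coincide.
\qed
\end{proof}

\paragraph{Characteristic functions.}
Let $X$ be a random vector in $\Z^s$ with finite support, and let $W(\vth)=\Ex\,\ee(\vth X)$.
For a positive integer $G$, put $\Theta_G=\{0,\frac1G,\dots,\frac{G-1}{G}\}^s$.
Orthogonality of characters gives the following.

\begin{proposition}\label{prop:fourier}
Let $\vth$ be uniform in the real cube $[0,1)^s$, or uniform in $\Theta_G$ for some $G$ such that $\|X\|_\infty<G$ always holds.
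Then $\Pr[X=\vo]=\Ex_{\vth}\operatorname{Re}W(\vth)$, and $\Pr[X=\vz]\le\Ex_{\vth}|W(\vth)|$ for every $\vz$.
\end{proposition}

\section{Sparse Updates \& Phase Bounds}\label{sec:phase}

An \emph{update} of a solution of~\eqref{MC} exchanges the chosen options in some of the bricks.
It preserves feasibility exactly when the differences of the vectors sum to zero.
In this section we show that the absence of such updates is witnessed by a single frequency $\vth$.

The idea is to draw an update at random.
There are few possible sums, so some sum is fairly likely.
If the characteristic function has a small argument wherever it is large, then the sum $\vo$ is about as likely as any other.
We need two versions of this observation.
In the first, each brick is changed with small probability.

\begin{lemma}\label{lem:return}
Let $R_1,\dots,R_n$ be disjoint finite sets, and let each element $o$ of them have a vector $\vv_o\in\Z^m$ and a number $q_o\ge0$.
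Put $Q_i=\sum_{o\in R_i}q_o$, and assume that
\[
 \sum_i Q_i^2\le\frac1{256}
 \qquad\text{and}\qquad
 \Big|\sum_o q_o\sin(2\pi\vth\vv_o)\Big|\le\frac18\quad\text{for all }\vth\in\R^m .
\]
Independently for each $i$, draw $o\in R_i$ with probability $q_o$, and draw nothing with probability $1-Q_i$.
Let $X$ be the sum of the vectors drawn.
Then $\Pr[X=\vz]\le1.02\Pr[X=\vo]$ for every $\vz$.
\end{lemma}
\begin{proof}
We have $W(\vth)=\prod_i(1+\zeta_i)$, where $\zeta_i=\sum_{o\in R_i}q_o(\ee(\vth\vv_o)-1)$ and $|\zeta_i|\le2Q_i\le\frac18$.
For complex $\zeta$ with $|\zeta|\le\frac12$, the principal logarithm satisfies $|\ln(1+\zeta)-\zeta|\le|\zeta|^2$.
So $W(\vth)$ has an argument of absolute value at most
\[
 \Big|\sum_i\operatorname{Im}\zeta_i\Big|+4\sum_iQ_i^2\le\frac18+\frac1{64}=\frac9{64}.
\]
Hence $\operatorname{Re}W(\vth)\ge0.99\,|W(\vth)|$ for all $\vth$, and Proposition~\ref{prop:fourier} gives the claim.
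\qed
\end{proof}

In the second version each vector is drawn with probability one half.
A family of vectors is \emph{zero-sum-free} if no nonempty subfamily sums to $\vo$.

\begin{lemma}\label{lem:zsf}
Let $\vv_1,\dots,\vv_r\in\Z^s$ be zero-sum-free, with at most $2^M$ distinct subset sums, and let $r\ge M+2$.
Let $G$ be an odd integer with $G>\sum_i\|\vv_i\|_\infty$.
Then some $\vth\in\Theta_G$ satisfies
\[
 \sum_{i}\langle\vth\vv_i\rangle^2\le\frac{M+3}{7}
 \qquad\text{and}\qquad
 \Big|\sum_i\langle\vth\vv_i\rangle\Big|>\frac13 .
\]
\end{lemma}
\begin{proof}
Let $X$ be the sum of a uniformly random subfamily.
Then $\Pr[X=\vo]=2^{-r}$, while some value of $X$ has probability at least $2^{-M}$.
Writing $\psi_i=\langle\vth\vv_i\rangle$, we have
\[
 W(\vth)=\prod_i\frac{1+\ee(\psi_i)}2=\Big(\prod_i\cos(\pi\psi_i)\Big)\exp\Big(\pi\mathrm{i}\sum_i\psi_i\Big),
\]
and all the cosines are positive.

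Call $\vth$ \emph{heavy} if $|W(\vth)|\ge2^{-M-3}$.
Suppose that $|\sum_i\psi_i|\le\frac13$ for every heavy $\vth\in\Theta_G$.
Then $\operatorname{Re}W\ge\frac12|W|$ at the heavy points.
At the other points, $\operatorname{Re}W\ge-|W|\ge\frac12|W|-\frac32\cdot2^{-M-3}$.
Averaging over $\Theta_G$ and using Proposition~\ref{prop:fourier}, we get
\[
 2^{-r}\ge\frac12\cdot2^{-M}-\frac3{16}\cdot2^{-M}>2^{-M-2},
\]
which contradicts $r\ge M+2$.

So some heavy $\vth$ has $|\sum_i\psi_i|>\frac13$.
For $|\psi|\le\frac12$ we have $\cos(\pi\psi)\le\exp(-\pi^2\psi^2/2)\le2^{-7\psi^2}$.
Since $\vth$ is heavy, this gives $7\sum_i\psi_i^2\le M+3$.
\qed
\end{proof}

\section{Certificate for Feasibility}\label{sec:feas}

We prove Theorem~\ref{thm:feas} by letting a short list of rules vote on each pair of options in a brick.
In this section, $\vx^*$ is the lexicographically smallest feasible solution of~\eqref{MC}, with the first brick being the most significant.
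We put $\gamma=1/(16d)$ and $G=128\,dm\Delta$.

For $\tau\in[1,G/4]$, define a $G$-periodic function $\chi_\tau$ on the integers as follows.
It is $+1$ on the residues in $[\tau,G/2-\tau]$, it is $-1$ on their negatives, and it is $0$ elsewhere.

\begin{definition}[Rule]\label{def:rule}
A \emph{rule} is one of the following functions $h(p,o)$ of two options $p,o$ from the same brick $O_i$.
\begin{enumerate}
\item The \emph{order rule} is $h(p,o)=\operatorname{sign}(o-p)$.
\item The \emph{wave rule} with parameters $j\in[0,n]$, $\vw\in[0,G-1]^m$, and $\tau\in[1,G/4]$ is $h(p,o)=\chi_\tau(\vw(\va_o-\va_p))$ if $i>j$, and $h(p,o)=0$ if $i\le j$.
\end{enumerate}
Given a list of rules, $p$ \emph{beats} $o$ if the sum of $h(p,o)$ over the list is positive.
\end{definition}

Every rule takes values in $\{-1,0,1\}$ and satisfies $h(p,o)=-h(o,p)$.
Theorem~\ref{thm:feas} will follow from the next statement.

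\begin{theorem}\label{thm:vote}
There are a set of $\Oh(d^2\log N)$ bricks and a list of $\Oh(d^2\log N)$ rules such that, in every brick $O_i$ outside the set, $x^*_i$ beats all other options.
\end{theorem}

We first look for a single rule that is slightly better than chance.
Call the elements of $R_i=O_i\setminus\{x_i^*\}$ \emph{rivals}.
For $o\in R_i$ put $\vv_o=\va_o-\va_{x_i^*}$, and call $o$ \emph{lower} if $o<x_i^*$.
The \emph{advantage} of a rule $h$ under a probability distribution $\mu$ on the rivals is $\sum_i\sum_{o\in R_i}\mu_o\,h(x_i^*,o)$.

\begin{lemma}\label{lem:weak}
If $\mu(R_i)\le\gamma^2$ for every $i$, then some rule has advantage at least $\gamma$.
\end{lemma}
\begin{proof}
Suppose that every rule has advantage less than $\gamma$.
The order rule shows that the lower rivals have total mass more than $(1-\gamma)/2>0.46$.

Next we use the wave rules.
Let $\alpha_\tau=\sin(2\pi\tau/G)-\sin(2\pi(\tau-1)/G)$ for $\tau\in[1,G/4]$.
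These numbers are nonnegative and sum to one, and $\sin(2\pi\rho/G)=\sum_\tau\alpha_\tau\chi_\tau(\rho)$ for every integer $\rho$.
Hence, for every $j$ and every $\vth\in\frac1G\Z^m$,
\[
 \Big|\sum_{i>j}\sum_{o\in R_i}\mu_o\sin(2\pi\vth\vv_o)\Big|<\gamma ,
\]
where the absolute value is obtained by considering both $\vth$ and $-\vth$.
Rounding an arbitrary $\vth\in\R^m$ to this grid changes each sine by at most $2\pi m\Delta/G\le\gamma$.
So the same inequality holds for all real $\vth$, with $2\gamma$ on the right.

Put $q_o=d\mu_o$ and draw rivals as in Lemma~\ref{lem:return}.
Let $S_j$ be the sum of the vectors drawn in the bricks $j+1,\dots,n$, and let $P_j=\Pr[S_j=\vo]$.
We have $\sum_iQ_i^2\le d^2\gamma^2=\frac1{256}$ and $2\gamma d=\frac18$.
Thus Lemma~\ref{lem:return} applies to each suffix of the bricks, and
\begin{equation}\label{eq:mode}
 \Pr[S_j=\vz]\le1.02\,P_j\qquad\text{for all $j$ and $\vz$.}
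\end{equation}

We bound $P_0$ from above by adding one brick at a time.
We have $P_n=1$ and
\[
 P_{j-1}=(1-Q_j)P_j+\sum_{o\in R_j}q_o\Pr[S_j=-\vv_o].
\]
If $o\in R_j$ is lower, then $\Pr[S_j=-\vv_o]=0$.
Indeed, otherwise $o$ and some rivals from distinct later bricks would form an update that keeps $\vx^*$ feasible and makes it lexicographically smaller.
For the other rivals we use~\eqref{eq:mode}.
If $Q_j^-$ is the sum of $q_o$ over the lower rivals in $R_j$, this gives $P_{j-1}\le(1-Q_j^-+0.02\,Q_j)P_j$.
Therefore
\[
 P_0\le\exp(-0.46d+0.02d)\le2^{-d/2}.
\]

On the other hand, the expected number of rivals drawn is $d$.
With probability at least $\frac12$, at most $2d$ are drawn, and then $S_0\in[-4d\Delta,4d\Delta]^m$.
So some value of $S_0$ has probability at least $\frac12(9d\Delta)^{-m}$.
By~\eqref{eq:mode} and~\eqref{eq:d}, $P_0\ge\frac13(9d\Delta)^{-m}>2^{-d/2}$, a contradiction.
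\qed
\end{proof}

\begin{proof}[of Theorem~\ref{thm:vote}]
Start with an empty set of bricks and an empty list of rules.
Give each rival $o\in R_i$ in a brick outside the set the weight $\exp(-\frac\gamma2\sum_hh(x_i^*,o))$, where the sum is over the current list.
Let $\Psi$ be the total weight.
Initially $\Psi<N$.

While $\Psi\ge1$, let $\mu$ be the distribution proportional to the weights, and do the following.
If some brick has $\mu(R_i)>\gamma^2$, add it to the set.
This multiplies $\Psi$ by less than $1-\gamma^2$.
Otherwise, append the rule given by Lemma~\ref{lem:weak}.
Since $\exp(-x)\le1-x+x^2$ for $|x|\le1$, this multiplies $\Psi$ by at most $1-\frac{\gamma^2}2+\frac{\gamma^2}4$.

After at most $4\gamma^{-2}\ln N+1=\Oh(d^2\log N)$ rounds we have $\Psi<1$.
Then every remaining rival has weight less than one, which means that it is beaten by the option of $\vx^*$ in its brick.
\qed
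\end{proof}

\begin{proof}[of Theorem~\ref{thm:feas}]
The string lists the rules of Theorem~\ref{thm:vote}, and the option $x_i^*$ for each brick in the set.
An option takes $\Oh(\log N)$ bits.
A rule takes $\Oh(\log N+m\log G)$ bits, which is $\Oh(\log N+d)$ by~\eqref{eq:d}.
This gives the claimed length.

In a brick without a listed option, the decoder scans the options and keeps a champion, which it replaces whenever the next option beats it.
The option $x_i^*$ becomes the champion when it is read, and by antisymmetry it is never replaced.
Each comparison takes time $(d\log N)^{\Oh(1)}$.
\qed
\end{proof}

\section{Lifting and Sensitivity}\label{sec:lift}

The previous argument used that the first changed brick decides whether an update is an improvement.
With arbitrary costs, this can depend on cancellations far down in their binary expansions.
We therefore leave the costs to linear programming duality, and we refine the relaxation until it agrees with an optimal solution in almost all bricks.
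This section analyzes one refinement.

We first remove ties from the costs.

\begin{lemma}\label{lem:generic}
We may assume that no family of at most $2d$ distinct options has a relation among its costs.
\end{lemma}
\begin{proof}
Let $H=2dN^{2d}+1$, let $\kappa(o)=\sum_{s=0}^{2d-1}H^so^s$, and replace $c_o$ by $Uc_o+\kappa(o)$, where $U=N\kappa(N)+1$.
The decoder can compute these numbers.
Any signed sum of the values $\kappa(o)$ over distinct options is smaller than $U$ in absolute value.
So an optimum for the new costs is an optimum for the old ones, and a relation among the new costs is also a relation among the $\kappa(o)$.

Suppose that $\sum_o\epsilon_o\kappa(o)=0$ is a relation among at most $2d$ options.
The integers $\sum_o\epsilon_oo^s$, for $s\in[0,2d-1]$, are smaller than $H$ in absolute value, so they all vanish.
This is impossible, because the Vandermonde matrix of distinct numbers is nonsingular.
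\qed
\end{proof}

From now on the costs are those of Lemma~\ref{lem:generic}, and $\vx^*$ is a fixed optimal solution.

\begin{definition}[State]\label{def:state}
A \emph{state} consists of a set $C_i\subseteq O_i$ of \emph{candidates} for each brick, and a \emph{lifted vector} $\ha_o\in\Z^s$ for each candidate, whose first $m$ coordinates are $\va_o$.
A \emph{move} is an ordered pair $(p,o)$ of distinct candidates from one brick.
Its \emph{vector} is $\ha_o-\ha_p$, and its \emph{projection} is $\va_o-\va_p$.
The \emph{rank} of the state is the dimension of the span of the vectors of all moves.

A set of moves is \emph{faithful} if, whenever the projections of at most $d$ of them (with repetitions allowed) sum to $\vo$, so do their vectors.
A state is \emph{valid} if $x_i^*\in C_i$ for all $i$ and its set of moves is faithful.
\end{definition}

The initial state, with $C_i=O_i$ and $\ha_o=\va_o$, is valid.
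The reverse of a move is a move.
So by Lemma~\ref{lem:rel}, the vectors of any $d$ moves of a valid state have a relation.
In particular, its rank is less than $d$.

Given multipliers $\vy\in\R^s$, the \emph{reduced cost} of a candidate is $c_o-\vy\ha_o$.
The \emph{reference} $r_i$ is the smallest candidate of minimum reduced cost in $C_i$.
Brick $i$ is \emph{tied} if this minimum is attained more than once.
It is \emph{wrong} if it is not tied and $r_i\ne x_i^*$.
For a wrong brick we write $\vv_i=\ha_{x_i^*}-\ha_{r_i}$.

\begin{lemma}\label{lem:lp}
Every valid state has a list of fewer than $d$ moves $(p,o)$ such that the system of equations $\vy(\ha_o-\ha_p)=c_o-c_p$ is solvable, all its solutions give the same references and ties, and the following holds.
\begin{enumerate}[label=(\roman*)]
\item Fewer than $d$ bricks are tied.
\item The vectors $\vv_i$ of the wrong bricks are zero-sum-free.
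\item Their sum $\sum_i\vv_i$ is a sum of fewer than $d$ points, each in the convex hull of $\vo$ and the vectors of the moves.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider the linear program with a variable $z_o\ge0$ for each candidate,
\[
 \min\Big\{\sum_oc_oz_o\ \Big|\ \sum_{o\in C_i}z_o=1\text{ for all }i,\quad\sum_i\sum_{o\in C_i}z_o(\ha_o-\ha_{x_i^*})=\vo\Big\}.
\]
It is feasible, because $\vx^*$ is a solution, and it is bounded.
Its dual is to maximize $D(\vy)=\sum_i\min_{o\in C_i}(c_o-\vy(\ha_o-\ha_{x_i^*}))$.
Let $V$ be the span of the vectors of all moves.
Call a move \emph{tight} if both its options have minimum reduced cost.
Choose a maximizer $\vy$ of $D$ for which the span $V'$ of the vectors of the tight moves has the largest dimension.

We claim that $V'=V$.
Otherwise, take a nonzero $\vxi\in V$ orthogonal to $V'$.
Along the line $\vy+\sigma\vxi$, the current minimizers of each brick keep equal reduced costs.
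They all remain minimizers for $\sigma$ in some maximal closed interval with $0$ in its interior.
On this interval $D$ is affine, and hence constant.
The interval has a finite endpoint, since some move has a vector not orthogonal to $\vxi$.
At that endpoint a move with such a vector becomes tight, which contradicts the choice of $\vy$.

List tight moves whose vectors form a basis of $V$.
Their equations determine the restriction of $\vy$ to $V$, and thus all differences of reduced costs within a brick.

For~(i), suppose that $d$ bricks are tied, and take a tight move from each.
Their vectors have a relation.
Multiplying it by $\vy$ gives a relation among the costs of at most $2d$ distinct options, which Lemma~\ref{lem:generic} excludes.

For~(ii), suppose that the vectors $\vv_i$ of a nonempty set of wrong bricks sum to $\vo$.
Replace $x_i^*$ by $r_i$ in these bricks.
The solution stays feasible.
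Its cost changes by the same amount as its reduced cost, and the reduced cost strictly decreases.
This contradicts the optimality of $\vx^*$.

For~(iii), let $\vz$ be an optimum of the linear program.
By complementary slackness, $z_{r_i}=1$ in every brick that is not tied.
The last constraint then says that $\sum_i\vv_i$ equals the sum of $\sum_{o\in C_i}z_o(\ha_o-\ha_{x_i^*})$ over the tied bricks.
\qed
\end{proof}

Fix the references given by Lemma~\ref{lem:lp}.
For an odd $G$, a vector $\vth\in\Theta_G$, and a candidate $o\in C_i$, define
\[
 \phi(o)=\lfloor\vth(\ha_o-\ha_{r_i})\rceil,\qquad\psi(o)=\langle\vth(\ha_o-\ha_{r_i})\rangle .
\]
Then $\psi(r_i)=0$, and every move $(p,o)$ satisfies
\begin{equation}\label{eq:split}
 \vth(\ha_o-\ha_p)=\big(\phi(o)-\phi(p)\big)+\big(\psi(o)-\psi(p)\big).
\end{equation}
\emph{Appending $\phi$} means adding $\phi(o)$ to $\ha_o$ as a new last coordinate, for every candidate $o$.
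We put $\eta=1/(12d^2)$ and $M=\lceil d\log(2n+1)\rceil$.

The next theorem plays the role of the sensitivity theorem of~\cite{HKLV}.
Arbitrarily many bricks may be wrong, but only a few of them are wrong by much when seen through $\vth$.

\begin{theorem}\label{thm:sens}
Suppose that at least $M+2$ bricks of a valid state are wrong.
Let $\hat\Delta\ge1$ be an integer bounding the absolute values of the entries of the lifted vectors, and let $G=2n\hat\Delta+1$.
Then there is $\vth\in\Theta_G$ such that at most $21d^4(M+3)$ wrong bricks have $|\psi(x_i^*)|>\eta$, and one of the following holds.
\begin{enumerate}[label=(\Alph*)]
\item Some candidate has $|\psi(o)|>2d\eta$.
\item All candidates have $|\psi(o)|\le2d\eta$, and appending $\phi$ increases the rank.
\end{enumerate}
\end{theorem}
\begin{proof}
Take a maximal subfamily of the vectors $\vv_i$ that has no relation.
It has fewer than $d$ members, and every $\vv_i$ is a combination of them with coefficients in $\{-1,0,1\}$.
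So the vectors $\vv_i$ have at most $(2n+1)^d\le2^M$ distinct subset sums.
By Lemma~\ref{lem:lp}(ii), we may apply Lemma~\ref{lem:zsf}.
As $\psi(x_i^*)=\langle\vth\vv_i\rangle$, it gives $\vth\in\Theta_G$ with
\[
 \sum_{i\text{ wrong}}\psi(x_i^*)^2\le\frac{M+3}7
 \qquad\text{and}\qquad
 \Big|\sum_{i\text{ wrong}}\psi(x_i^*)\Big|>\frac13 .
\]
By the first inequality, at most $(M+3)/(7\eta^2)\le21d^4(M+3)$ wrong bricks have $|\psi(x_i^*)|>\eta$.

Suppose that neither (A) nor (B) holds.
Since appending $\phi$ does not increase the rank, $\phi(o)-\phi(p)$ is a linear function of the vector of the move $(p,o)$.
By~\eqref{eq:split}, there is then a $\vxi$ with $\psi(o)-\psi(p)=\vxi(\ha_o-\ha_p)$ for all moves.
Since (A) fails, these values are at most $4d\eta$ in absolute value.
Now Lemma~\ref{lem:lp}(iii) gives
\[
 \Big|\sum_{i\text{ wrong}}\psi(x_i^*)\Big|=\Big|\vxi\sum_{i\text{ wrong}}\vv_i\Big|\le d\cdot4d\eta=\frac13,
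\]
a contradiction.
\qed
\end{proof}

\section{Certificate for Optimal Solutions}\label{sec:opt}

The decoder for Theorem~\ref{thm:opt} starts from the initial state and works in stages.
For each stage, the string supplies a list of moves and a list of \emph{exceptions}, which are bricks with a prescribed option.
For each stage but the last, it also supplies an odd number $G$ and a vector $\vth\in\Theta_G$.
A stage proceeds as follows.
\begin{enumerate}[label=(\arabic*)]
\item Solve the equations of the listed moves by Gaussian elimination, and compute the references.
\item In the last stage, output the prescribed option for each exception and the reference for every other brick.
\item In any other stage, compute $\phi$ and $\psi$, and append $\phi$.
In each exception keep only the prescribed option.
In every other brick keep the candidates with $|\psi(o)|\le\eta$.
\end{enumerate}
We call step~(3) a \emph{refinement}.

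The intended string always lists the moves of Lemma~\ref{lem:lp}, and it always prescribes the options of $\vx^*$.
If fewer than $M+2$ bricks are wrong, the stage is the last one, and the exceptions are all tied and all wrong bricks.
The output is then $\vx^*$.
Otherwise, $G$ and $\vth$ are those of Theorem~\ref{thm:sens}, and the exceptions are the tied bricks together with the wrong bricks having $|\psi(x_i^*)|>\eta$.

It remains to see that this process ends quickly.

\begin{lemma}[Refinement Lemma]\label{lem:refine}
On the intended string, every state is valid, and there are fewer than $2d$ refinements.
\end{lemma}

Before proving the lemma, we derive the theorem from it.

\begin{proof}[of Theorem~\ref{thm:opt}]
By Lemma~\ref{lem:refine}, the lifted vectors have at most $m+2d\le3d$ coordinates.
So a refinement multiplies the bound $\hat\Delta$ by at most $9d$, and in every stage $\log G=\Oh(\log n+d\log d)$.
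In one stage, the moves take $\Oh(d\log N)$ bits, and $G$ and $\vth$ take $\Oh(d\log G)$ bits.
There are $\Oh(d^4M)=\Oh(d^5\log N)$ exceptions, each of $\Oh(\log N)$ bits.
There are at most $2d$ stages, so the total is $\Oh(d^6\log^2N)$ bits.
The decoder clearly runs in polynomial time.
This proves the statement about~\eqref{MC}.

Now consider~\eqref{IP}.
For each variable $j$ and each $p\in[l_j+1,u_j]$, create a brick with two options.
The first has vector $\vo$ and cost $0$.
The second has the $j$-th column of $A$ as its vector, and cost $f_j(p)-f_j(p-1)$.
Order the bricks by $j$ and then by $p$, and use the right-hand side $\ve{b}-A\ve{l}$.

A solution of this instance of~\eqref{MC} gives a solution $\vx$ of~\eqref{IP}, in which $x_j-l_j$ is the number of bricks of $j$ that take their second option.
By convexity, $f(\vx)-f(\ve{l})$ is at most the cost of the multiple-choice solution.
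Conversely, every feasible $\vx$ arises with equality.
So an optimum gives an optimum, and a string of the claimed length exists.

The number of bricks may be exponential, so the decoder must not enumerate them.
It follows the bricks named in the string individually, and this suffices to solve the equations in each stage.
Consider the bricks of a variable $j$ that have not been exceptions.
As long as they have two candidates, the moves from their first to their second option all have the same vector $\vw_j$.
Indeed, $\lfloor\cdot\rceil$ is odd, so the appended coordinate is $\lfloor\vth\vw_j\rceil$ for either choice of the reference.
These bricks are all reduced to their references at the same time, namely in the first stage with $|\langle\vth\vw_j\rangle|>\eta$, or else in the last stage.

The reference is the second option if and only if the difference of the two costs is less than $\vy\vw_j$.
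This difference is nondecreasing in $p$, also after the perturbation of Lemma~\ref{lem:generic}, because both $f_j$ and $\kappa$ are convex.
Hence the values of $p$ concerned form an initial segment.
The decoder finds it by binary search and corrects the count for the exceptions.
\qed
\end{proof}

\begin{proof}[of Lemma~\ref{lem:refine}]
A refinement keeps every option $x_i^*$, by the choice of the exceptions.
For the rest of the claim, take any finite number of refinements from the start, and split them into two kinds of elementary operations: appending $\phi$, and deleting one move together with its reverse.

In case~(A) of Theorem~\ref{thm:sens}, let $o\in C_i$ have $|\psi(o)|>2d\eta$.
The move $(r_i,o)$ does not survive the refinement.
We first delete all moves that do not survive, with $(r_i,o)$ as the last one, and then append $\phi$.
In case~(B), we first append $\phi$ and then delete the moves.
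After the last refinement considered, we delete all remaining moves.

\emph{The set of moves stays faithful.}
Deletions do no harm.
When $\phi$ is appended, every move still present has $|\psi(o)-\psi(p)|\le4d\eta$.
Suppose that the projections of at most $d$ of these moves sum to $\vo$.
Then their old vectors sum to $\vo$.
By~\eqref{eq:split}, the sum of their new coordinates is an integer of absolute value at most $4d^2\eta=\frac13$, so it is zero.
In particular, all states are valid.

Call a deletion \emph{essential} if the current vector of the deleted move is not a sum of fewer than $d$ current vectors of moves that remain after it.

\emph{Fewer than $d$ deletions are essential.}
Suppose that $d$ of them are.
By Lemma~\ref{lem:rel}, the projections of the $d$ deleted moves have a relation.
Among the moves with a nonzero coefficient, consider the one deleted first.
Just before its deletion, all these moves and their reverses are present.
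By faithfulness, the relation holds for their current vectors.
So the vector of this move is a sum of fewer than $d$ vectors of remaining moves, a contradiction.

\emph{Case~(A) occurs fewer than $d$ times.}
After the deletion of $(r_i,o)$, the vector $\vv$ of every remaining move has $|\langle\vth\vv\rangle|\le2\eta$.
A sum $\vv'$ of fewer than $d$ such vectors has $|\langle\vth\vv'\rangle|\le2d\eta<|\psi(o)|$.
Hence this deletion is essential.

\emph{Case~(B) occurs fewer than $d$ times.}
Follow the dimension of the span of the current vectors of the present moves.
Appending $\phi$ never decreases it, and in case~(B) increases it.
A deletion decreases it by at most one, and only if the deletion is essential.
At the end the dimension is zero.
So case~(B) occurs at most as often as there are essential deletions.
\qed
\end{proof}

\begin{proof}[of Corollary~\ref{cor:main}]
For~(i) and~(ii), let $t$ be the target or the capacity, and discard items of size larger than $t$.
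If $n>t$, Bellman's algorithm runs in polynomial time, and the empty certificate suffices.
Otherwise, $d=\Oh(k)$ and $\log N=\Oh(k)$.
Then~(i) follows from Theorem~\ref{thm:feas}.
For~(ii), add items of zero profit and of sizes $1,2,4,\dots,2^{\lfloor\log t\rfloor}$ to turn the inequality into an equation, and use Theorem~\ref{thm:opt} with the negated profits as costs.

For~(iii) we use two results of Eisenbrand and Weismantel~\cite{EW}.
First, the problem can be solved in time $(2m\Delta)^{\Oh(m^2)}$ times a polynomial in the input size.
This is polynomial if $n\ge(2m\Delta)^{m^2}$, so assume that $n$ is smaller.
Second, if the problem is feasible, then every optimal vertex of the linear relaxation is within $\ell_1$-distance $m(2m\Delta+1)^m$ of an integer optimum.
The verifier computes such a vertex and tightens the bounds accordingly.
Then $\log N=\Oh(m^2\log(2m\Delta))$, and Theorem~\ref{thm:opt} applies.

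For~(iv), let $\Gamma=\Z_{q_1}\times\dots\times\Z_{q_m}$ with all $q_j\ge2$, so that $m\le\log|\Gamma|$.
If $n>|\Gamma|$, dynamic programming over $\Gamma$ takes polynomial time.
Otherwise, represent the group elements by their least nonnegative residues.
For each $j\in[m]$, add a brick whose options are $0,-q_j,\dots,-nq_j$ times the $j$-th unit vector.
This gives an equivalent instance of~\eqref{MC} with $\Delta\le|\Gamma|^2$ and $N\le|\Gamma|^{\Oh(1)}$, and Theorem~\ref{thm:feas} applies.
\qed
\end{proof}

\subsection*{Open Problems}

Two questions remain.
The first is the right length.
Our decoders never look at the target, and the items $1,2,4,\dots,2^{k-1}$ show that such a decoder needs $\Omega(k)$ bits.
Does \PN{Subset Sum} have certificates of length $k^{1+o(1)}$?
The second concerns choices that are not independent.
A solution of~\eqref{MC} is a basis of a partition matroid, and our updates rely on the freedom to change different bricks separately.
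Does the problem of finding a spanning tree of exact total weight, with $k$-bit edge weights, have a polynomial certificate?

\end{document}
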